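\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\C}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Hyp}{\mathbb H^3}
\newcommand{\Teich}{\mathrm{Teich}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Doubly degenerate correspondences]{Doubly degenerate algebraic correspondences\\ and sphere-filling matings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct algebraic correspondences that mate a polynomial whose Julia set is a dendrite with a totally degenerate Kleinian group. Their dynamical planes are filled by equivariant Peano curves. The group can be any totally degenerate group without accidental parabolics on the Bers boundary of a sphere with an even number of punctures. For each group we obtain uncountably many polynomials near the Chebyshev polynomial, infinitely many of them postcritically finite. The construction rests on a double limit theorem, valid near the Chebyshev mating for every filling lamination. Its main ingredient is a rigidity theorem for Beltrami coefficients that are almost invariant under a quasi-Fuchsian group.
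\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When the two sides of a quasi-Fuchsian group degenerate towards distinct filling laminations, Thurston's double limit theorem \cite{Thu86} provides a limiting group whose limit set is the whole sphere. This limit set is the image of an equivariant Peano curve \cite{CT07,Mj14a}. Rational maps show the same picture when two polynomials with dendrite Julia sets are mated \cite{Mil04}. Bullett and Penrose \cite{BP94} discovered that a group and a polynomial can also be mated with each other, the outcome being an algebraic correspondence. In this paper we construct such matings with both sides degenerate.

The existing mating theorems for punctured spheres keep one side non-degenerate. In \cite{MM25,LLM24} the group is Fuchsian. Luo, Mj and Mukherjee let the group degenerate while the polynomial stays in the principal hyperbolic component. They proved that the resulting Bers slices are bounded \cite{LMM25}, and later found matings with degenerate groups on the boundaries of such slices \cite[Theorem~D]{LMM26}. They also asked for a double limit theorem \cite[Question~1.2(8)]{LMM25}. The following is item (6) in the list of open problems of Lomonaco and Mukherjee \cite{LoM25}.

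\begin{question}\label{qn}
Can polynomials with connected Julia set be mated with Bers boundary groups as correspondences, and can the limit set be a Peano curve?
\end{question}

\subsection*{A double limit theorem}
Fix an odd integer $d\ge3$ and put $D=2d-1$. Let $\Teich$ be the Teichm\"uller space of the sphere with $d+1$ punctures, viewed as a space of marked Fuchsian groups with base point $\Gamma_0$. A measured lamination is \emph{filling} if its support is minimal and meets every simple closed geodesic. Let $T$ be the Chebyshev polynomial defined by
\[
T(z-1/z)=z^D-z^{-D}.
\]
Its mating with $\Gamma_0$ is a B-involution $F^0$, and the associated correspondence lives on a chain of $d+1$ spheres. Let $\mathscr B^{\rm ch}$ be the part of the external fiber over $\Gamma_0$ with the same chain structure. Each $F\in\mathscr B^{\rm ch}$ has a quasiconformal deformation $F_\Gamma$ for every $\Gamma\in\Teich$. If $F$ is the mating of $P$ with $\Gamma_0$, then $F_\Gamma$ is the mating of $P$ with $\Gamma$. These notions are recalled in \S\ref{sec:chain}.

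\begin{thmx}\label{A}
Let $\lambda$ be a filling lamination. There are a neighborhood $\mathcal O$ of $[\lambda]$ in the Thurston compactification and a neighborhood $\mathcal N$ of $F^0$ in $\mathscr B^{\rm ch}$ such that the correspondences associated with
\[
F_\Gamma,\qquad F\in\mathcal N,\quad \Gamma\in\mathcal O\cap\Teich,
\]
form a pre-compact subset of the character variety. All their limits have bi-degree $(D,D)$ and live on a chain of $d+1$ spheres.
\end{thmx}

The set $\mathcal N$ contains the matings of all periodically repelling, finitely renormalizable polynomials close to $T$. The filled Julia sets of these polynomials have no interior.

\subsection*{Sphere-filling matings}
The standard generators $g_j$, $j\in\mathbb Z/2d$, of the punctured sphere group act on the circle $\T=\mathbb R/\mathbb Z$ of angles. We write $g_j^{-1}=g_{j^*}$. For a monic polynomial $P$ with connected and locally connected Julia set, write $a\sim_Pb$ if the rays of angles $-a$ and $-b$ land together. Let $\sim_\lambda$ be the smallest closed equivalence relation on $\T$ that identifies the two ends of each lifted leaf of $\lambda$. Then $\T/\!\sim_P$ is the Julia set of $P$. Likewise, $\T/\!\sim_\lambda$ is the limit set of a Bers boundary group $G_\lambda$ with ending lamination $\lambda$ \cite{Mj14a,Mj14b,DM16}.

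We call $P$ \emph{non-recurrent} if all its cycles are repelling and its critical orbits do not return to the critical puzzle pieces of some depth (Definition~\ref{def:nr}). Every neighborhood of $T$ contains uncountably many such polynomials, and infinitely many postcritically finite ones.

\begin{thmx}\label{B}
Let $\lambda$ be a filling lamination, let $P$ be a non-recurrent polynomial sufficiently close to $T$, and let $\Gamma_n\to[\lambda]$. After passing to a subsequence, the correspondences mating $P$ with $\Gamma_n$ converge to a correspondence $\mathfrak C$ on a chain of spheres $\mathfrak W$, with uniformizing rational map $R:\mathfrak W\to\C$. There are continuous maps $\xi:\T\to\C$ and $\xi_j:\T\to\mathfrak W$, with $R\circ\xi_j=\xi$, such that the following hold.
\begin{enumerate}
\item The parametrized limit sets of the conformal matings converge uniformly to $\xi$. The map $\xi$ is surjective, and the images of the $\xi_j$ cover $\mathfrak W$.
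\item The fibers of $\xi$ are exactly the classes of the equivalence relation generated by $\sim_P$ and $\sim_\lambda$.
\item $\mathfrak C$ sends $\xi_j(\theta)$ to the $D$ points $\xi_k(g_j\theta)$, $k\ne j^*$.
\end{enumerate}
\end{thmx}

Thus the sphere is obtained by gluing the Julia set of $P$ to the limit set of $G_\lambda$. Item (3) records the action of the group. It also records that of the polynomial, because $g_j\theta=D\theta$ on the $j$-th arc of $\T$. In this sense $\mathfrak C$ is a mating of $P$ and $G_\lambda$, and Question~\ref{qn} has a positive answer for these pairs.

\subsection*{Stability of the fundamental tile}
Both theorems follow from the fact that the degenerating fundamental tile keeps its shape when the polynomial is perturbed.

\begin{thmx}\label{Cthm}
Let $\lambda$ be a filling lamination. There is a neighborhood $\mathcal O$ of $[\lambda]$ with the following property. For every $\epsilon>0$ there is a neighborhood $\mathcal N$ of $F^0$ in $\mathscr B^{\rm ch}$ such that, for all $F\in\mathcal N$ and $\Gamma\in\mathcal O\cap\Teich$, the natural conformal map between the fundamental tiles of $F^0_\Gamma$ and $F_\Gamma$ extends to a $(1+\epsilon)$-quasiconformal homeomorphism of $\C$.
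\end{thmx}

\subsection{Comments on the proofs}
The boundedness theorem of \cite{LMM25} uses the Riemann map of an attracting basin. In our situation no such domain survives in the limit. We use instead that $F^0_\Gamma$ is the quotient of a quasi-Fuchsian group $G_\Gamma$ by an involution (\S\ref{sec:cheb}). A perturbation of $T$ that separates its critical values destroys this description.

Suppose that the tiles of $F^0_\Gamma$ and $F_\Gamma$ are related by a map of bounded dilatation. Pulling this map back gives a conjugacy outside small neighborhoods of the critical points. Its Beltrami coefficient is almost invariant under $G_\Gamma$. The elements of $G_\Gamma$ that matter at small scales are arbitrarily long words, so the errors could accumulate. The key point is that the errors made along a reduced word occupy a small proportion of each of a family of \emph{disjoint} sets (Lemma~\ref{lem:key}). Hence the total error is small whatever the length of the word.

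Rigidity of geometric limits then shows that the conjugacy is nearly conformal at every scale along the tile (\S\ref{sec:rigid}). So a bounded distortion of the tile is automatically small, and a connectedness argument in $\Teich$ gives Theorems~\ref{A} and~\ref{Cthm} (\S\ref{sec:stab}). Theorem~\ref{B} follows by showing that puzzle pieces shrink uniformly (\S\ref{sec:peano}).

\subsection{Connections with related work}
Taking the quotient of a symmetric mating to obtain a mating with a Chebyshev polynomial is a known device for rational maps \cite{YZ01,Mil04}. Chebyshev-like maps were mated with Hecke groups in \cite{BF05}. The use of geometric limits to prove rigidity in the thick part is due to McMullen \cite[Chapter~2]{McM96}, and we follow his argument in the first case of Proposition~\ref{prop:rigid}. We rely on \cite{LLM24} for matings with Fuchsian groups, and on the work of Mj, Das, Series and Ohshika for Cannon--Thurston maps.

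\subsection{Open questions}
Our results are local in the polynomial and require $d$ to be odd. In particular, they do not settle \cite[Question~1.2(8)]{LMM25} as it is posed, for polynomials tending to the boundary of the principal hyperbolic component.

\begin{question}
Does Theorem~\ref{B} hold for all polynomials with strictly preperiodic critical points? Is the correspondence $\mathfrak C$ determined by $P$ and the support of $\lambda$ up to conformal conjugacy?
\end{question}

\subsection*{Notation}
We write $\sigma(\theta)=D\theta$ and $I_j=[\frac j{2d},\frac{j+1}{2d}]\subset\T$. An arc of \emph{level} $k$ is a component of some $\sigma^{-k}(I_j)$.

\section{B-involutions on a chain of spheres}\label{sec:chain}

\subsection{External fibers}
Let $\Pi$ be the ideal polygon in $\D$ with vertices $x_j=e^{\pi ij/d}$ and sides $s_j=(x_j,x_{j+1})$. Let $g_j$ be the reflection in $s_j$ followed by complex conjugation. It maps $s_j$ to $s_{j^*}$, where $j^*=-1-j$. These maps generate $\Gamma_0$. We use the same notation for the corresponding objects of any $\Gamma\in\Teich$.

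The Bowen--Series map $A_\Gamma$ equals $g_j$ on the half-plane cut off by $s_j$. There is a homeomorphism $\mathfrak h_\Gamma:\T\to\partial\D$ that conjugates $\sigma$ to $A_\Gamma$ and sends $j/2d$ to $x_j$. Through it the group acts on $\T$, and this action does not depend on $\Gamma$.

An element of the \emph{external fiber} $\mathscr B_\Gamma$ is a B-involution $F:\overline\Omega\to\C$ with connected non-escaping set, together with a conformal map $\phi$ from $\D$ onto the escaping set that conjugates $A_\Gamma$ to $F$. The map $\phi$ extends continuously to the vertices of $\Pi$, and the \emph{fundamental tile} $Z(F)=\phi(\overline\Pi)$ is the complement of $\Omega$. We use the following results from \cite[\S\S14--15, Appendix~A]{LLM24} and \cite[\S\S3--5, \S9]{LMM25}.

\smallskip\noindent\textbf{(B1)} The components $\Omega_a$ of $\Omega$ are Jordan domains. For each $a$ there are a sphere $\C_a$, a Jordan domain $\mathfrak D_a\subset\C_a$, and a rational map $R_a:\C_a\to\C$ sending $\overline{\mathfrak D_a}$ homeomorphically onto $\overline{\Omega_a}$. The degree of $R_a$ is the number of sides of $\Omega_a$. There are an involution $\tau$ of the indices and M\"obius maps $\eta_a=\eta_{\tau a}^{-1}:\C_a\to\C_{\tau a}$, sending $\mathfrak D_a$ to the exterior of $\mathfrak D_{\tau a}$, such that
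\begin{equation}\label{eq:F}
F|_{\Omega_a}=R_{\tau a}\circ\eta_a\circ(R_a|_{\mathfrak D_a})^{-1}.
\end{equation}
The spheres are joined at nodes lying over the touching points of the $\Omega_a$. This gives a tree of spheres $\mathfrak W$ with maps $R$ and $\eta$. The associated correspondence sends $z$ to the points of the fiber $R^{-1}(R(\eta z))$, counted with multiplicity, with $\eta z$ removed once.

\smallskip\noindent\textbf{(B2)} A $K$-quasiconformal conjugacy from $A_\Gamma$ to $A_{\Gamma'}$ induces a $K$-quasiconformal conjugacy from any $F\in\mathscr B_\Gamma$ to a map $F_{\Gamma'}\in\mathscr B_{\Gamma'}$. It respects the maps $\phi$ and lifts to the trees of spheres.

\smallskip\noindent\textbf{(B3)} Let $P$ be a monic centered polynomial of degree $D$ with connected Julia set that is periodically repelling and at most finitely renormalizable. Then $P$ has a unique conformal mating $F\in\mathscr B_\Gamma$, which depends continuously on $P$ in this class. The map $\phi$ extends continuously to $\overline\D$. The fibers of the parametrized limit set $\phi\circ\mathfrak h_\Gamma$ are the classes of $\sim_P$.

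\subsection{The chain structure}
Let $\mathscr B^{\rm ch}$ be the set of $F\in\mathscr B_{\Gamma_0}$ for which $\phi(x_j)=\phi(x_k)$ exactly when $k\in\{j,d-j\}$. Convergence in $\mathscr B^{\rm ch}$ means that, after normalization, the maps $R_a$, $\eta_a$, $\phi$ and the nodes converge. The following description applies to $F\in\mathscr B^{\rm ch}$ and to all its deformations $F_\Gamma$.

The set $\Omega$ is a chain of $d+1$ components. The two \emph{end components} $\Omega_\pm$ have one side each and are exchanged by $\tau$. The other components are the \emph{middle components}. They have two sides each, so their maps $R_a$ are quadratic.

By \eqref{eq:F}, $F|_{\Omega_+}$ is a M\"obius map onto $\C\setminus\overline{\Omega_-}$, which contains $\overline{\Omega_+}$. We normalize so that
\[
0\in\Omega_+,\quad\infty\in\Omega_-,\quad\phi(x_0)=1,\quad F(z)=\rho^{\pm1}z\ \text{ on }\Omega_\pm,\quad|\rho|>1.
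\]
Put $V^\pm_k(F)=\rho^{\mp k}\Omega_\pm$ and $V_k(F)=V_k^+(F)\cup V_k^-(F)$.

\begin{defn}
We say that $F$ is \emph{$m$-close} if each quadratic map $R_a$ has one critical value in $V^+_{2m}(F)$ and one in $V^-_{2m}(F)$.
\end{defn}

By (B2), this property passes from $F$ to every $F_\Gamma$.

\subsection{Puzzle pieces}
A \emph{piece of depth $k$} of $F$ is a component of $F^{-k}(\Omega)$. Pieces are simply connected, and two of them are nested or disjoint. The map $F$ sends a piece of depth $k\ge1$ properly onto a piece of depth $k-1$. For a polynomial, the corresponding pieces are cut out by the $k$-th preimages of the closed rays of angles $j/2d$.

The rays $\theta$ and $\frac12-\theta$ of $T$ land together, and no others do. Rays landing at repelling periodic points are stable under perturbation. Hence the matings in (B3) lie in $\mathscr B^{\rm ch}$ when $P$ is close to $T$, and they tend to $F^0$ as $P\to T$.

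\begin{defn}\label{def:nr}
A monic centered polynomial with connected Julia set is \emph{non-recurrent} if all its cycles are repelling and, for some $k_0$, the orbit of no critical value meets a piece of depth $k_0$ containing a critical point.
\end{defn}

Such a polynomial is not infinitely renormalizable, so (B3) applies. Along the orbit of a piece, at most one piece of depth at least $k_0$ contains a critical point. Hence there is $\Delta=\Delta(P)$ such that every mating $F$ of $P$ satisfies
\begin{equation}\label{eq:deg}
\deg(F^k|_Y)\le\Delta\quad\text{for every $k$ and every piece $Y$ of depth $k$.}
\end{equation}

To obtain examples, consider the points of the Julia set of $T$ whose orbits avoid the critical pieces of a large depth. They form a hyperbolic set, which moves holomorphically near $T$. The critical values $\pm2i$ of $T$ are fixed points in this set. Each of their neighborhoods contains uncountably many of its points, including infinitely many preperiodic ones. By transversality \cite{BE09}, the positions of the $D-1$ critical values relative to these moving fixed points are local coordinates at $T$. So we can place the critical values independently at any points of the moving set close to $\pm2i$. The resulting polynomials are non-recurrent.

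\section{The Chebyshev mating and doubly degenerate groups}\label{sec:cheb}

\subsection{A quotient construction}
The involution $\iota(z)=-1/z$ exchanges $\D$ with its exterior and satisfies $\iota g_j\iota=g_{d-1-j}$. It acts on $\T$ by $\varsigma(\theta)=\frac12-\theta$. Since $d$ is odd, $\iota$ commutes with the hyperbolic generator $\gamma=g_{(d-1)/2}$. The two maps have the same fixed points $\pm i$.

Represent $\Gamma\in\Teich$ by a Beltrami coefficient on $\D$, and extend it by $\iota$ to the exterior. This deforms $\Gamma_0$ to a quasi-Fuchsian group $G=G_\Gamma$, normalized by a M\"obius involution $\iota$. Choose the coordinate so that
\[
\iota(z)=-z,\qquad \gamma(z)=\gamma'(0)z,\qquad \kappa:=|\gamma'(0)|>1,\qquad x_0=1.
\]
Let $\widetilde\xi:\T\to\Lambda(G)$ be the equivariant parametrization of the limit set.

Let $\widetilde Z$ be the union of the two closed ideal polygons with vertices $x_j$, one in each component of the domain of discontinuity. Its complement consists of $2d$ Jordan domains $U_j$, with $\widetilde\xi(I_j)\subset\overline{U_j}$, and
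\begin{equation}\label{eq:pp}
g_j(U_j)=\C\setminus\overline{U_{j^*}}.
\end{equation}
Write $U_+\ni0$ and $U_-\ni\infty$ for the domains of $\gamma$ and $\gamma^{-1}$. The others are the \emph{middle} domains. Put $\widetilde V_k^\pm=\gamma^{\mp k}U_\pm$ and $\widetilde V_k=\widetilde V_k^+\cup\widetilde V_k^-$.

The map equal to $g_j$ on each $U_j$ commutes with $\iota$, so it descends under $z\mapsto z^2$. Squaring is injective on each component of the domain of discontinuity. On the limit set it identifies exactly $\widetilde\xi(\theta)$ and $\widetilde\xi(\varsigma\theta)$. The quotient is therefore the conformal mating $F^0_\Gamma$ of $T$ and $\Gamma$, with parametrized limit set $\xi^0=\widetilde\xi^{\,2}$. All its quadratic maps $R^0_a$ have critical values $0$ and $\infty$.

\subsection{Degeneration}
The reflection $\varsigma$ induces a reflection of $\D/\Gamma_0$ that fixes the closed geodesic of $\gamma$ pointwise. It cannot preserve the support of a filling lamination. Otherwise, the leaves could cross this geodesic only orthogonally, since a leaf would not cross its mirror image. A leaf that crosses twice would then be closed. So if $\lambda$ is filling, then $\lambda$ and $\varsigma\lambda$ have distinct supports, and the following known results apply.

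\begin{theorem}\label{thm:klein}
Let $\Gamma_n\to[\lambda]$ with $\lambda$ filling.
\begin{enumerate}
\item The groups $G_{\Gamma_n}$ converge strongly to the doubly degenerate group $G_\infty$ with ending laminations $\lambda$ and $\varsigma\lambda$. It has no accidental parabolics, and its limit set is $\C$ \cite{Thu86,Ohs90,Eva04,BCM12}.
\item The maps $\widetilde\xi_n$ converge uniformly to the Cannon--Thurston map of $G_\infty$ \cite{Mj14a,MS17,MO17}.
\item The fibers of this map are the classes of the equivalence relation generated by $\sim_\lambda$ and $\sim_{\varsigma\lambda}$ \cite{Mj14b,DM16}.
\end{enumerate}
\end{theorem}

\begin{defn}
A set $\mathcal X\subset\Teich$ is \emph{regular} if the marked groups $G_\Gamma$, $\Gamma\in\mathcal X$, form a pre-compact set of representations, and there is $M>1$ such that for all of them
\[
\kappa\ge1+1/M,\qquad\widetilde Z\subset\{1/M\le|z|\le M\}.
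\]
\end{defn}

Compact sets are regular, and so are finite unions of regular sets. Algebraic limits of the $G_\Gamma$ are discrete and faithful. Hence on a regular set $\kappa$ is bounded, the injectivity radius along the axis of $\gamma$ is bounded below, and the points $x_j$ stay a definite distance apart.

\begin{lem}\label{lem:reg}
Let $\lambda$ be filling.
\begin{enumerate}
\item If $\Gamma_n\to[\lambda]$, the spherical diameters of the pieces of depth $k$ of $F^0_{\Gamma_n}$ tend to $0$ as $k\to\infty$, uniformly in $n$.
\item There is a connected regular set that contains $\Gamma_0$ and $\mathcal O\cap\Teich$, for some neighborhood $\mathcal O$ of $[\lambda]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A piece of depth $k$ is the square of a Jordan domain whose closure meets the limit set in $\widetilde\xi_n(I)$, with $I$ an arc of level $k$. The boundary of this domain consists of the two hyperbolic geodesics joining the ends of $\widetilde\xi_n(I)$. By Theorem~\ref{thm:klein}(2), the arc $\widetilde\xi_n(I)$ is uniformly small. By the Gehring--Hayman theorem \cite[\S4.6]{Pom92}, applied in the coordinate $z$ or $1/z$, the diameters of the geodesics are at most a universal multiple of its diameter.

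(2) Let $\Gamma_n\to[\lambda]$. The groups converge, and $\gamma$ is loxodromic in the limit. By (1), there is $k$ with $\widetilde V_k^+\subset\{|z|<1\}$ and $\widetilde V_k^-\subset\{|z|>1\}$ for all $n$. By \eqref{eq:pp},
\[
\widetilde Z\subset\gamma\overline{U_+}\cap\gamma^{-1}\overline{U_-}\subset\{\kappa^{-k-1}\le|z|\le\kappa^{k+1}\}.
\]
So every sequence converging to $[\lambda]$ is regular. It follows that $\mathcal O\cap\Teich$ is regular for some neighborhood $\mathcal O$. The Thurston compactification is a closed ball, so we may take this set connected. Now add a path to $\Gamma_0$.
\end{proof}

\section{Rigidity of almost invariant Beltrami coefficients}\label{sec:rigid}

Fix a regular set $\mathcal X$, and let $G=G_\Gamma$ with $\Gamma\in\mathcal X$. Constants in this section may depend on $\mathcal X$, but not on $\Gamma$.

\begin{defn}
A Beltrami coefficient $\mu$ is \emph{$m$-invariant} if $\mu=0$ on $\widetilde Z$ and $g_j^*\mu=\mu$ on $U_j\setminus g_j^{-1}(\widetilde V_m)$ for all $j$.
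\end{defn}

By \eqref{eq:pp}, almost every $z$ satisfies $z\in U_j$ or $g_jz\in U_{j^*}$. Hence an $m$-invariant $\mu$ satisfies
\begin{equation}\label{eq:step}
g_j^*\mu(z)=\mu(z)\quad\text{for almost every $z$ such that $z,\,g_jz\notin\widetilde V_m$.}
\end{equation}

\subsection{Admissible points}
Use the upper half-space model of $\Hyp$. For $q\in\Hyp$, let $\nu_q$ be the visual probability measure, and put $\ell(q)=\log|q|/\log\kappa$. The function $\ell$ records the projection to the axis of $\gamma$. It is uniformly Lipschitz, and $\ell(\gamma q)=\ell(q)+1$.

Call a pair $(g,\pm)$ \emph{outward} if the edge from $g$ to $g\gamma^{\mp1}$ in the Cayley tree of $G$ points away from the identity. In this case $gU_\pm\cap\widetilde Z=\emptyset$. A point $p\in\Hyp$ is \emph{$k$-admissible} if
\[
\pm\,\ell(g^{-1}p)\ge-k\quad\text{for every outward pair }(g,\pm).
\]

Fix $\epsilon_0>0$ smaller than the Margulis constant and smaller than the injectivity radius at all points within distance $1$ of the axis of $\gamma$. The components of the $\epsilon_0$-thin part of $\Hyp$ are horoballs or tubes.

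\begin{lem}\label{lem:adm}
\begin{enumerate}
\item There is $k$ such that $(z,r)$ is $k$-admissible whenever $z\in\widetilde Z$ and $0<r\le2M$.
\item A point within distance $L$ of a $k$-admissible point is $(k+CL)$-admissible.
\item If a component of the $\epsilon_0$-thin part contains a $k$-admissible point, then all points of its closure are $(k+C)$-admissible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $\widetilde Z$ is connected and contains $z$ and $\pm1$. So its visual diameter from $p=(z,r)$ is bounded below. Suppose that $(g,+)$ is outward and $\ell(g^{-1}p)<-k$. Then $g^{-1}\widetilde Z$ lies in $\{|w|\ge1/M\}\cup\{\infty\}$, whose visual diameter from $g^{-1}p$ is $O(\kappa^{-k})$. This bounds $k$. The other sign is symmetric.

(2) This follows from the Lipschitz property of $\ell$.

(3) The component is convex. A geodesic segment whose projection to a translate of the axis is long enough passes within distance $1$ of that translate. Such a segment cannot lie in the thin part.
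\end{proof}

The constant in the next lemma does not depend on the word length of $g$.

\begin{lem}\label{lem:key}
Let $\mu$ be $m$-invariant, and let $p$ be $k$-admissible.
\begin{enumerate}
\item If $g\in G$ and $gp$ is $k$-admissible, then $\nu_p\{g^*\mu\ne\mu\}\le C_k\kappa^{-2m}$.
\item In the visual metric of $p$, the coefficient $\mu$ vanishes almost everywhere outside the $C_k\kappa^{-m}$-neighborhood of $\Lambda(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integer $l\ge2k$, independent of $\Gamma$, with $M\kappa^{-l}\le\kappa^{-k}/2$. We may assume that $m\ge l$. Note that $\widetilde V_l^+\subset\{|z|\le\kappa^{-k}/2\}$, and symmetrically for $\widetilde V_l^-$.

(1) Write $g=a_N\cdots a_1$ as a reduced word, and put $u_i=a_i\cdots a_1$ for $0\le i\le N$. By \eqref{eq:step}, up to a null set,
\begin{equation}\label{eq:bad}
\{g^*\mu\ne\mu\}\subset\bigcup_iu_i^{-1}\widetilde V_m.
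\end{equation}
The vertices $u_i^{-1}$ form the geodesic from $1$ to $g^{-1}$ in the Cayley tree. Every edge issuing from one of them points away from $1$ or away from $g^{-1}$. In the first case we use the admissibility of $p$, and in the second that of $gp$. This gives
\[
|\ell(u_ip)|\le k\quad\text{for all }i.
\]
In particular, the word contains no subword $\gamma^r$ with $|r|>2k$.

Let $\mathcal A=\C\setminus(\overline{U_+}\cup\overline{U_-})$. Up to a null set, $\gamma^{\mp(l+1)}\mathcal A=\widetilde V_l^\pm\setminus\widetilde V_{l+1}^\pm$. We claim that the sets
\[
\mathcal A_i^\pm=u_i^{-1}\gamma^{\mp(l+1)}\mathcal A
\]
are pairwise disjoint. By \eqref{eq:pp}, a non-trivial reduced word that begins and ends with $\gamma^{\pm1}$ maps $\mathcal A$ into $U_+\cup U_-$, and hence off $\mathcal A$. Two of our sets differ by a word $\gamma^{\pm(l+1)}u_iu_j^{-1}\gamma^{\pm(l+1)}$, with some choice of the two signs. The word $u_iu_j^{-1}$ contains no power of $\gamma$ longer than $2k\le l$. So after reduction the whole word still begins and ends with $\gamma^{\pm1}$, unless the indices and the signs of the two sets agree. This proves the claim.

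For $q=(x,t)$, the density of $\nu_q$ at $z$ is proportional to $t^2/|q-z|^4$. If $\ell(q)\ge-k$, it varies by a bounded factor on $\widetilde V_l^+$. The area of $\widetilde V_r^+$ is $\kappa^{-2r}$ times that of $U_+$. Taking $q=u_ip$, we obtain
\[
\nu_p(u_i^{-1}\widetilde V_m^+)\le C\kappa^{-2(m-l)}\nu_p(\mathcal A_i^+).
\]
The same holds with the other sign. Summing these inequalities over the disjoint sets $\mathcal A_i^\pm$ and using \eqref{eq:bad} proves (1).

(2) Let $z$ lie in the domain of discontinuity, and choose $g$ with $gz\in\widetilde Z$. Define $u_i$ as above. For almost every such $z$, either $\mu(z)=0$ or $z\in u_i^{-1}\widetilde V_m^\pm$ for some $i$ and some sign. In the second case, the edge of $(u_i^{-1},\pm)$ points towards $g^{-1}$, so the pair is outward. By admissibility, $u_i^{-1}\widetilde V_m^\pm$ has visual diameter $O(\kappa^{k-m})$ from $p$. It contains one of the limit points $u_i^{-1}(0)$ and $u_i^{-1}(\infty)$.
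\end{proof}

\subsection{Near conformality}
Let $h$ be a homeomorphism of $\C$. A \emph{blow-up of $h$ at $p\in\Hyp$} is a map $N'\circ h\circ N$ fixing $0,1,\infty$, where $N$ and $N'$ are M\"obius maps and $N$ sends $(0,1)\in\Hyp$ to $p$.

\begin{prop}\label{prop:rigid}
Fix $K$ and $k$. Let $\Gamma_n\in\mathcal X$ and $m_n\to\infty$. Let $h_n$ be $K$-quasiconformal with Beltrami coefficient $m_n$-invariant for $G_{\Gamma_n}$, and let $p_n$ be $k$-admissible. Then any blow-ups $H_n$ of $h_n$ at $p_n$ converge uniformly to the identity.
\end{prop}

\begin{proof}
Pass to a subsequence with $H_n\to H$. We must show that $H$ is conformal. Conjugate $G_{\Gamma_n}$ by the inner M\"obius map of the blow-up, so that $p_n=(0,1)$, and call the resulting group $G_n$.

\smallskip\noindent\textbf{Case (a): the injectivity radius at $p_n$ is bounded below.}
We may assume that $G_n$ converges geometrically to a torsion-free discrete group $G'$, and that $\Lambda(G_n)$ converges to a compact set $\Lambda'$. By Lemma~\ref{lem:key}(2), $H$ is conformal off $\Lambda'$.

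Let $g_n\in G_n$ converge to $g\in G'$. By Lemmas~\ref{lem:adm}(2) and~\ref{lem:key}(1), the $K^2$-quasiconformal map $H_ng_nH_n^{-1}$ is conformal off a set whose area tends to $0$. Hence $HgH^{-1}$ is conformal. So the Beltrami coefficient $\mu_H$ is $G'$-invariant.

The injectivity radius on the convex core of a quasi-Fuchsian manifold is at most a constant $r_0$ that depends only on the surface \cite{Can96}. It follows that the injectivity radius of $G'$ is at most $r_0$ on the interior of the convex hull of $\Lambda'$.

Suppose that $\mu_H\ne0$. Choose a density point $x$ of $\Lambda'$ at which $\mu_H$ is non-zero and approximately continuous, and which is fixed by no non-trivial element of $G'$. A geodesic ray to $x$ cannot end in a component of the thin part, so it visits the thick part at arbitrarily late times. Take a geometric limit based at such points. We obtain a discrete group that preserves a non-zero constant Beltrami coefficient and has injectivity radius at most $r_0$ on all of $\Hyp$. Such a group fixes $\infty$, so it is elementary. But then its injectivity radius is unbounded, a contradiction.

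\smallskip\noindent\textbf{Case (b): the injectivity radius at $p_n$ tends to $0$.}
Then $p_n$ lies in a component $\mathbb U_n$ of the $\epsilon_0$-thin part, and its distance to $\partial\mathbb U_n$ tends to infinity. We may assume that the one or two ideal points of $\mathbb U_n$ converge. Let $B_0$ be a closed Euclidean disk avoiding their limits.

The lower boundary of $\mathbb U_n$ over $B_0$ has height comparable to a number $r_n\to0$. Indeed, for a tube with ideal points $\zeta,\zeta'$ the height over $z$ is comparable to a constant times $|z-\zeta||z-\zeta'|$, and a horoball is the case $\zeta=\zeta'$. Here a factor is omitted if the ideal point is $\infty$.

By Lemma~\ref{lem:adm}, the points $(z,r_n)$, $z\in B_0$, are uniformly admissible, and their injectivity radii are bounded below. Case (a) applies to any sequence of them. So for every disk $B$ of radius $r_n$ centered in $B_0$, there is a complex affine map $L_B$ with
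\[
|H_n-L_B|\le o(1)\diam H_n(B)\quad\text{on }B,
\]
uniformly in $B$.

Cover $B_0$ by such disks with bounded overlap. Take a subordinate partition of unity $\psi_B$ with gradients $O(1/r_n)$. For a test function $\psi$ supported in $B_0$,
\[
\Big|\int H_n\,\bar\partial\psi\Big|\le\sum_B\Big|\int(H_n-L_B)\,\bar\partial(\psi\psi_B)\Big|\le o(1)\sum_Br_n\diam H_n(B).
\]
By quasiconformality, $(\diam H_n(B))^2$ is comparable to the area of $H_n(B)$. The last sum is therefore bounded, by the Cauchy--Schwarz inequality. Hence $H$ is holomorphic off at most two points, and so it is conformal.
\end{proof}

\begin{cor}\label{cor:smooth}
For all $K$ and $\epsilon>0$ there is $m$ with the following property. Let $h$ be a $K$-quasiconformal map fixing $\infty$, with $m$-invariant Beltrami coefficient. Then for each middle domain $U_j$, the map $h|_{\partial U_j}$ extends to a $(1+\epsilon)$-quasiconformal homeomorphism of $U_j$ onto $h(U_j)$.
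\end{cor}

\begin{proof}
The domain $U_j$ lies in $\{|z|\le M\}$. For $z\in U_j$, put $r(z)=\dist(z,\widetilde Z)$. Fix $\epsilon'>0$. By Lemma~\ref{lem:adm}(1) and Proposition~\ref{prop:rigid}, if $m$ is large then for each $z\in U_j$ there is a complex affine map $L$ with
\[
|h-L|\le\epsilon'r(z)|L'|\quad\text{on }B(z,2r(z)).
\]

Let $\varrho\le r/2$ be a smooth function comparable to $r$, with bounded gradient. The constants here can be taken universal. Let $\omega$ be a smooth radial probability density supported in $\D$. Define
\[
h'(z)=\int h\big(z+\varrho(z)w\big)\,\omega(w)\,dA(w).
\]
This averaging fixes affine maps. Differentiating the kernel gives
\[
|h'(z)-L(z)|\le\epsilon'r(z)|L'|,\qquad|\nabla(h'-L)(z)|\le C\epsilon'|L'|.
\]
For small $\epsilon'$, the map $h'$ is thus a local diffeomorphism of $U_j$ into $h(U_j)$, with dilatation at most $1+\epsilon$. It extends continuously by $h$ to the boundary. So it is a proper local homeomorphism between disks, and hence a homeomorphism.
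\end{proof}

\section{Stability of the fundamental tile}\label{sec:stab}

For $F\in\mathscr B^{\rm ch}$ and $\Gamma\in\Teich$, consider the \emph{natural map}
\[
c=\phi\circ(\phi^0)^{-1}:Z(F^0_\Gamma)\to Z(F_\Gamma).
\]
It is a homeomorphism, conformal in the interior, and it conjugates the two B-involutions on the boundary. Let $\delta(\Gamma,F)\in[0,\infty]$ be the infimum of $\log K$ over the $K$-quasiconformal extensions of $c$ to the middle components.

The complement of $\Omega_+\cup\Omega_-$ is a fundamental annulus for $z\mapsto\rho z$. So each such extension extends further, with the same dilatation, to a homeomorphism of $\C$ satisfying $h(\rho^0z)=\rho h(z)$. We call these homeomorphisms \emph{adapted}. They fix $0,1,\infty$, they send $V_k(F^0_\Gamma)$ to $V_k(F_\Gamma)$, and they all agree on $\bigcup_{k\in\mathbb Z}(\rho^0)^kZ(F_\Gamma^0)$. Here and below, maps are glued along analytic arcs, which are removable.

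As $\Gamma'\to\Gamma$, there are conjugacies from $A_\Gamma$ to $A_{\Gamma'}$ with dilatation tending to $1$. Composing with the two conjugacies they induce by (B2) takes adapted maps for $\Gamma$ to adapted maps for $\Gamma'$. Hence $\delta(\cdot,F)$ is continuous.

\subsection{The base group}

\begin{lem}\label{lem:start}
Let $F_n\to F^0$ in $\mathscr B^{\rm ch}$. Then $\delta(\Gamma_0,F_n)\to0$. For every $m$, the map $F_n$ is $m$-close when $n$ is large.
\end{lem}

\begin{proof}
We claim that $\phi_n'/(\phi^0)'\to1$ uniformly on each side $s_j$. This holds on compact parts of $s_j$, so consider one of its ends. Let $\beta_n$ be the corresponding double point.

The critical values of the maps $R_a$ of $F_n$ tend to $0$ and $\infty$. So by \eqref{eq:F}, the branch of $F_n^2$ adjacent to $\phi_n(s_j)$ extends to a holomorphic germ $f_n$ at $\beta_n$, and $f_n\to f^0$ on a fixed disk. In the coordinate $\sqrt z$, the germ $f^0$ is a parabolic M\"obius map.

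Choose a half-plane coordinate $w$ that puts our end of $s_j$ at infinity, such that $f_n\phi_n(w)=\phi_n(w\pm1)$ on a quadrant. By the Koebe theorem, $f_n(z)-z=o(|z-\beta_n|)$ along the image of a vertical line in this quadrant. So $f_n'(\beta_n)=1$. For large $n$, the germ $f_n$ is therefore a simple parabolic germ. Its repelling Fatou coordinates $\Phi_n$ converge, and
\begin{equation}\label{eq:fatou}
\Phi_n'(z)=b_n(z-\beta_n)^{-2}\big(1+O(z-\beta_n)\big)
\end{equation}
uniformly in $n$, where $b_n\to b\ne0$ (see \cite{Shi00}).

Fix a large height $t$. For large $n$, the $f_n$-orbit of the image of a horizontal unit segment at height $t$ is a curve that tends to $\beta_n$ in both directions. It bounds a small invariant sepal, on which $\Phi_n$ is univalent. By analytic continuation, this curve is the image of the horocycle $\operatorname{Im}w=t$. So $\phi_n$ maps the horodisk onto the sepal.

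The function $\Phi_n\phi_n(w)-w$ is periodic, and by univalence it is bounded. By the maximum principle, it converges uniformly on the horodisk to the corresponding function for $F^0$, which is constant. Together with \eqref{eq:fatou}, this proves the claim.

For $\Gamma_0$ the domains $U_j$ are round disks, so the curves $\partial\Omega^0_a$ are smooth. By the claim, the natural map on each of them is the identity plus a function with Lipschitz constant $o(1)$. Extending that function to the plane with Lipschitz constant $o(1)$ shows that $\delta(\Gamma_0,F_n)\to0$. Also, the curves $\partial\Omega_\pm$ and the multipliers $\rho$ converge. Hence $V_{2m}(F_n)$ contains fixed neighborhoods of $0$ and $\infty$, which proves the second assertion.
\end{proof}

\subsection{A conjugacy away from the critical points}
Given $m$, let $E(F)$ be the part of $F^{-1}(V_m(F))$ lying in the middle components. It is a union of pieces of depth $m+1$.

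\begin{prop}\label{prop:conj}
Let $\mathcal X$ be regular, and let $m$ be large. Suppose that $F$ is $m$-close, $\Gamma\in\mathcal X$, and $\delta(\Gamma,F)\le1$. Then there is an adapted $6$-quasiconformal map $h$ that sends $E(F^0_\Gamma)$ onto $E(F_\Gamma)$ and satisfies
\[
F_\Gamma\circ h=h\circ F^0_\Gamma\quad\text{on }\overline{\Omega^0}\setminus E(F^0_\Gamma).
\]
\end{prop}

\begin{proof}
We omit $\Gamma$ from the notation. Let $h_0$ be an adapted $3$-quasiconformal map. By regularity, the annuli $V_m^\pm(F)\setminus\overline{V^\pm_{2m}(F)}$ have large modulus when $m$ is large. So for each middle index $a$, there is a $2$-quasiconformal homeomorphism $\chi_a$, supported in $V_m(F)$, that sends $0,\infty$ to the critical values of $R_a$.

Let $h$ be any adapted map. Then $\chi_a\circ h$ lifts to a homeomorphism $\widehat h_a$ with
\begin{equation}\label{eq:lift}
R_a\circ\widehat h_a=\chi_a\circ h\circ R_a^0.
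\end{equation}
Of the two lifts, we take the one with $\widehat h_a(\mathfrak D_a^0)=\mathfrak D_a$. On $\Omega^0_{\tau a}$ define
\[
h^*=R_{\tau a}\circ\eta_a\circ\widehat h_a\circ\eta^0_{\tau a}\circ\big(R^0_{\tau a}|_{\mathfrak D^0_{\tau a}}\big)^{-1}.
\]
This is a homeomorphism onto $\Omega_{\tau a}$, and $F\circ h^*=\chi_a\circ h\circ F^0$. It equals $c$ on the boundary, so these maps define a new adapted map $h^*$. It sends $E(F^0)$ onto $E(F)$.

All adapted maps agree on a connected set containing $Z(F^0)$ and $\partial V_m(F^0)$. Their lifts agree over that set. Hence $h^*|_{\partial E(F^0)}$ does not depend on $h$.

Define adapted maps $h_k$ inductively. On the middle components, let $h_{k+1}=h_k^*$ outside $E(F^0)$, and $h_{k+1}=h_0^*$ on $E(F^0)$. All these maps are $6$-quasiconformal. The sequence is eventually constant at each point whose orbit enters $Z(F^0)\cup E(F^0)$, and such points are dense. So $h_k$ converges, and its limit has the required properties.
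\end{proof}

\begin{prop}\label{prop:improve}
Let $\mathcal X$ be regular and $\epsilon>0$. There is $m$ such that, for every $m$-close $F$ and every $\Gamma\in\mathcal X$,
\[
\delta(\Gamma,F)\le1\quad\Longrightarrow\quad\delta(\Gamma,F)\le\epsilon.
\]
\end{prop}

\begin{proof}
Lift the map $h$ of Proposition~\ref{prop:conj} under $z\mapsto z^2$ to a map $\widetilde h$. Since $F_\Gamma$ is holomorphic and $c$ is conformal, the Beltrami coefficient of $\widetilde h$ is $m$-invariant for $G_\Gamma$.

Each middle component of $F^0_\Gamma$ is the square of a middle domain $U_j$. Squaring is univalent on $U_j$ and on $\widetilde h(U_j)$. The extension given by Corollary~\ref{cor:smooth} therefore descends to a $(1+\epsilon)$-quasiconformal extension of $c$.
\end{proof}

\subsection{The double limit theorem}

\begin{proof}[Proof of Theorem~\ref{Cthm}]
Let $\mathcal X$ be the connected regular set of Lemma~\ref{lem:reg}, and let $\mathcal O$ be the corresponding neighborhood. Let $0<\epsilon<1$, and take $m$ from Proposition~\ref{prop:improve}. By Lemma~\ref{lem:start}, every $F$ in some neighborhood $\mathcal N$ of $F^0$ is $m$-close and satisfies $\delta(\Gamma_0,F)\le1$.

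For such $F$, the continuous function $\delta(\cdot,F)$ takes no value in $(\epsilon,1]$ on $\mathcal X$. As $\mathcal X$ is connected and contains $\Gamma_0$, the function is at most $\epsilon$ on all of $\mathcal X$. Since $\epsilon$ is arbitrary, the adapted maps give the required extensions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Keep $\mathcal O$, $\mathcal N$ and $m$ as above, with $\epsilon=1/2$ and $m$ large. The maps $h$ of Proposition~\ref{prop:conj} form a pre-compact family of homeomorphisms. Hence the two critical values of each quadratic $R_a$ stay a definite distance from each other and from the middle components.

Choose the coordinate on each middle sphere so that $R_a(z)=N_a(z^2)$, where $N_a$ is the M\"obius map sending $0,\infty,1$ to $\chi_a(0),\chi_a(\infty),1$. On the end spheres take $R_\pm=\mathrm{id}$ and $\widehat h_\pm=h$. The maps $R_a$ are then pre-compact among maps of the same degree. The lifts $\widehat h_a$ in \eqref{eq:lift} are $12$-quasiconformal, fix $0$ and $\infty$, and send $1$ to $\pm1$. So they are pre-compact as well.

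Since $c$ is a conjugacy on the boundary,
\[
\eta_a\circ\widehat h_a=\widehat h_{\tau a}\circ\eta^0_a\quad\text{on }\partial\mathfrak D_a^0.
\]
By regularity, the maps $\eta_a^0$ are pre-compact, and the curves $\partial\mathfrak D^0_a$ have definite diameter. Hence the M\"obius maps $\eta_a$ are pre-compact.

The nodes are the images under $\widehat h_a$ of the nodes for $F^0_\Gamma$. So they stay apart and avoid the critical points. A bounded change of coordinates puts each $\eta_a$ in the form $1/z$. Thus the correspondences lie in a compact subset of one stratum of the character variety of \cite[\S3.2]{LMM25}.
\end{proof}

\section{Sphere-filling curves}\label{sec:peano}

Let $P$ be a non-recurrent polynomial whose mating $F$ lies in $\mathcal N$. Let $\Gamma_n\in\mathcal O$ converge to $[\lambda]$. Write $F_n=F_{\Gamma_n}$ and $F_n^0=F^0_{\Gamma_n}$, and let $\xi_n$ and $\xi^0_n$ be their parametrized limit sets. Let $h_n$ be the maps of Proposition~\ref{prop:conj}, with $m$ fixed. Distances in this section are spherical.

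After passing to a subsequence, the correspondences converge and $h_n\to h$. We may also assume that
\[
Z(F_n^0)\to Z^0,\qquad Z(F_n)\to Z=h(Z^0)
\]
in the Hausdorff topology. The set $V_m(F_n)$ stays a definite distance from the complement of $V_0(F_n)$. By \eqref{eq:F}, the maps $F_n$ have uniformly bounded derivative on each component of their domains.

\subsection{Equicontinuity}

\begin{lem}\label{lem:shrink}
The diameters of the pieces of depth $k$ of $F_n$ tend to $0$ as $k\to\infty$, uniformly in $n$.
\end{lem}

\begin{proof}
Let $Y$ be a piece of depth $k$, and let $Y_i$ be the piece of depth $i$ containing it. Call $j\le k-m$ a \emph{visit} if $F_n^j(Y)\subset V_m(F_n)$.

If $j$ is a visit, then $F_n^j$ maps $(Y_j,Y_{j+m})$ properly onto $(V_0^\pm,V_m^\pm)$. By \eqref{eq:deg}, the modulus of $Y_j\setminus\overline{Y_{j+m}}$ is bounded below. Visits at least $m$ apart give disjoint annuli. They separate $Y$ from $Z(F_n)$, which has definite diameter. So $Y$ is small if the number of visits is large.

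Suppose that the number of visits is bounded and $k$ is large. Then there is a time $j$, equal to $0$ or to a visit, that is followed by a large number $L$ of times without a visit. Take $y\in F_n^j(Y)$. The points $F_n^i(y)$, $0\le i<L$, avoid $E(F_n)$. So $h_n^{-1}$ carries them to an orbit of $F_n^0$. Let $Y^0$ be the piece of depth $L$ of $F_n^0$ containing $h_n^{-1}(y)$.

The boundary of a piece can meet $E(F^0_n)$ only if the piece lies in $E(F_n^0)$. So the conjugacy holds along the orbit of $\partial Y^0$ too, and $F_n^L$ maps $h_n(\partial Y^0)$ into $Z(F_n)$. It follows that $F_n^j(Y)\subset h_n(Y^0)$. This set is small by Lemma~\ref{lem:reg}(1).

If $j=0$, we are done. Otherwise $F_n^j(Y)$ is a small subset of $V_m(F_n)$. It is then surrounded in $V_0(F_n)$ by an annulus of large modulus. Pulling back with degree at most $\Delta$ shows that $Y$ is small.
\end{proof}

The map $\xi_n$ sends each arc of level $k$ into the closure of a piece of depth $k$. So the $\xi_n$ are equicontinuous, and we may assume that $\xi_n\to\xi$ uniformly. By Theorem~\ref{thm:klein}, the maps $\xi_n^0$ converge to a map $\xi^0$.

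\begin{lem}\label{lem:onto}
The map $\xi$ is surjective.
\end{lem}

\begin{proof}
Fix a word $g$. For large $k$, the set $g\widetilde V_k^+$ is disjoint from $\widetilde Z$ for all the groups $G_{\Gamma_n}$. For large $n$, it contains a fixed neighborhood of the limit of $g(0)$. The $G_\infty$-orbit of $0$ is dense in $\C$. Hence $Z^0$, and so $Z$, is nowhere dense.

The complement of the pieces of depth $k$ of $F_n$ accumulates only on
\[
\bigcup_{i\le k}(R\circ\eta\circ R^{-1})^i(Z),
\]
which is also nowhere dense. Any point off this set lies in a piece of depth $k$ for large $n$. Each piece meets $\xi_n(\T)$, so Lemma~\ref{lem:shrink} shows that $\xi(\T)$ is dense. It is also compact.
\end{proof}

\subsection{The fibers of $\xi$}
Let $\approx$ be the equivalence relation generated by $\sim_P$ and $\sim_\lambda$. Since $\lambda$ is filling, each non-trivial class of $\sim_\lambda$ is the closure of the set of ends of a chain of successively asymptotic leaves.

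\begin{lem}\label{lem:leaf}
If $a\approx b$, then $\xi(a)=\xi(b)$. If $a\sim_\lambda b$, $a\in I_j$ and $b\notin I_j$, then $\xi(a)\in Z$.
\end{lem}

\begin{proof}
Each $\xi_n$ respects $\sim_P$. Let $a,b$ be the ends of a leaf. For large $k$, let $\mathcal H_a$ and $\mathcal H_b$ be the hyperbolic half-planes, for $\Gamma_n$, over the arcs of level $k$ containing $a$ and $b$.

There are measured laminations $\lambda_n\to\lambda$ whose lengths on $\D/\Gamma_n$ tend to $0$ \cite[\S2]{Thu86}. The leaves of $\lambda_n$ joining these two arcs have transverse measure bounded below. Between $\mathcal H_a$ and $\mathcal H_b$ they cross at most $2k+1$ translates of $\Pi$. Hence the length of $\lambda_n$ is at least a fixed multiple of the distance between $\mathcal H_a$ and $\mathcal H_b$. So this distance tends to $0$.

By the Koebe theorem, the image under $\phi_n$ of a shortest segment between the half-planes has diameter tending to $0$. The images of the half-planes lie in pieces of depth $k$. Letting first $n$ and then $k$ tend to infinity gives $\xi(a)=\xi(b)$. If the leaf crosses $s_j$, so does the segment, and then $\xi(a)\in Z$.

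The first assertion now follows by continuity. For the second, either $a$ is an end of $I_j$, or some leaf in the class of $a$ crosses $s_j$. In both cases $\xi(a)\in Z$.
\end{proof}

\begin{lem}\label{lem:onZ}
If $\xi(a)=\xi(b)\in Z$, then $a\approx b$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of angles whose orbits avoid the two closed arcs of level $m$ containing $\pm\frac14$. These are the arcs that correspond to $V_m^\pm$.

Let $\theta\in\Sigma$. No tile along the geodesic ray from $\Pi$ to $\mathfrak h_{\Gamma_n}(\theta)$ is ever mapped into $V_m$. By induction along the ray, Proposition~\ref{prop:conj} gives $h_n\circ\phi_n^0=\phi_n$ on these tiles. Hence
\begin{equation}\label{eq:agree}
\xi_n=h_n\circ\xi_n^0\quad\text{on }\Sigma.
\end{equation}

The map $F_n$ preserves $\partial Z(F_n)$ and has bounded derivative. So $\xi(\theta)\in Z$ implies $\xi(\sigma\theta)\in Z$. As $V_m(F_n)$ stays away from $Z(F_n)$, we get $\xi^{-1}(Z)\subset\Sigma$. In the same way, $(\xi^0)^{-1}(Z^0)\subset\Sigma$.

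By \eqref{eq:agree}, we have $\xi^0(a)=\xi^0(b)\in Z^0$. By Theorem~\ref{thm:klein}(3), $a$ and $b$ are joined by a finite chain whose links are $\sim_\lambda$-pairs or pairs $(\theta,\varsigma\theta)$. All angles of the chain have the same image under $\xi^0$, so they lie in $\Sigma$. For a link $(\theta,\varsigma\theta)$, equation \eqref{eq:agree} gives $\xi_n(\theta)=\xi_n(\varsigma\theta)$. This means that $\theta\sim_P\varsigma\theta$. Hence $a\approx b$.
\end{proof}

\begin{prop}\label{prop:fibers}
If $\xi(a)=\xi(b)$, then $a\approx b$.
\end{prop}

\begin{proof}
Put $y=\xi(a)$. If $y\notin Z$, then $F_n$ converges near $y$ to a non-constant holomorphic map $f$, and $\xi(\sigma a)=\xi(\sigma b)=f(y)$.

Suppose first that $\xi(\sigma^ka)\notin Z$ for all $k$. For each $k$, a small disk around $y$ then lies in one piece of depth $k$ when $n$ is large. So $\xi_n(a)$ and $\xi_n(b)$ lie in a common piece of depth $k$. By (B2), this property does not depend on $n$. Lemma~\ref{lem:shrink} now gives $\xi_n(a)=\xi_n(b)$, so $a\sim_Pb$.

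Otherwise we argue by induction on the least $k$ with $\xi(\sigma^ka)\in Z$. The case $k=0$ is Lemma~\ref{lem:onZ}. Let $k\ge1$. By induction, all angles over $f(y)$ are $\approx$-equivalent.

We claim that chains can be lifted: if $\xi(\theta)=y$ and $u\approx\sigma\theta$, then there is $\theta'\approx\theta$ with $\sigma\theta'=u$. It suffices to treat one link. For $u\sim_P\sigma\theta$, this holds because $P$ is a branched covering. For $u\sim_\lambda\sigma\theta$, let $\theta\in I_j$ and put $\theta'=g_j^{-1}u$. Then $\theta'\sim_\lambda\theta$. Since $y\notin Z$, Lemma~\ref{lem:leaf} gives $\theta'\in I_j$, so $\sigma\theta'=u$. This proves the claim.

Suppose that $y$ is not a critical point of $f$. Choose $b'\approx a$ with $\sigma b'=\sigma b$. For large $n$, the map $F_n$ is injective near $y$. Hence $\xi_n(b')=\xi_n(b)$, so $b'\sim_Pb$.

Suppose that $y$ is a critical point of $f$. It is simple, by \eqref{eq:F}. So it is the limit of critical points $\xi_n(\theta_0)$ of $F_n$, for a fixed angle $\theta_0$. Choose $a'\approx a$ with $\sigma a'=\sigma\theta_0$. Near $y$, the critical point is the only preimage of its critical value under $F_n$. Hence $a'\sim_P\theta_0$, and $a\approx\theta_0$. The same argument gives $b\approx\theta_0$.
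\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By (B3), the mating of $P$ lies in $\mathcal N$ when $P$ is close to $T$. Item (2) is Lemma~\ref{lem:leaf} together with Proposition~\ref{prop:fibers}. The map $\xi$ is surjective by Lemma~\ref{lem:onto}. It remains to construct the lifts.

The uniformizing map $R_n$ has no critical values in the escaping set. So $\phi_n$ has $2d$ lifts $\phi_{n,j}$. We label them so that $\phi_{n,j}$ sends the half-plane cut off by $s_j$ into one of the domains $\mathfrak D_a$. By \eqref{eq:F},
\[
\eta_n\circ\phi_{n,j}=\phi_{n,j^*}\circ g_j
\]
on $s_j$, and hence on all of $\D$.

Let $\xi_{n,j}:\T\to\mathfrak W$ be the boundary maps of these lifts. The maps $R_n$ converge without loss of degree. So a connected set with small image under $R_n$ is uniformly small, and the $\xi_{n,j}$ are equicontinuous. Let $\xi_j$ be their limits along a subsequence. Then $\eta\circ\xi_j=\xi_{j^*}\circ g_j$, and the points $\xi_k(\theta)$ list the fiber $R^{-1}(\xi(\theta))$ with multiplicity. This proves (3). Since $\xi$ is surjective, it also shows that the images of the $\xi_j$ cover $\mathfrak W$.
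\end{proof}

\end{document}
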